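# The randomness notions between Martin-Löf and Oberwolfach randomness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle four open problems about randomness notions that arise from effective almost-everywhere theorems.

- A Martin-Löf random sequence is Oberwolfach random if and only if it is not LR-hard. Hence it computes all K-trivial sets exactly when it is almost everywhere dominating.
- Density randomness is strictly weaker than Oberwolfach randomness.
- Martin-Löf randomness suffices for the convergence of Birkhoff averages of lower semicomputable functions, without any ergodicity assumption.
- Some Turing complete Martin-Löf random real is a non-porosity point.

## 1. Introduction

Let $\lambda$ be the uniform measure on $2^{\mathbb N}$. We identify a sequence $Z$ with the real $0.Z$ and abbreviate Martin-Löf by ML.

- A *left-c.e. bounded test* is a nested sequence $(V_n)$ of uniformly $\Sigma^0_1$ classes with $\lambda V_n\le\beta-\beta_n$, where $(\beta_n)$ is a computable nondecreasing sequence of rationals with finite limit $\beta$. The test *captures* the members of $\bigcap_nV_n$. A sequence is *Oberwolfach random* if no such test captures it [1].
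- $Z$ is *density random* if it is ML-random and every $\Pi^0_1$ class containing $Z$ has Lebesgue density one at $Z$.
- $Z$ is *LR-hard* if every sequence that is ML-random relative to $Z$ is ML-random relative to $\emptyset'$.
- A set $C\subseteq[0,1]$ is *porous* at $z$ if, for some $\varepsilon>0$ and arbitrarily small $r>0$, the interval $(z-r,z+r)$ contains an open interval of length $\varepsilon r$ disjoint from $C$. A *non-porosity point* is a real $z$ such that no $\Pi^0_1$ class containing $z$ is porous at $z$.

### Previous results

Bienvenu, Greenberg, Kučera, Nies and Turetsky [1] proved that an ML-random sequence computes all K-trivial sets if and only if it is not Oberwolfach random.

Miyabe, Nies and Zhang [12], incorporating work of Andrews, Cai, Diamondstone, Lempp and Miller, gave three characterizations of density randomness. These use convergence of left-c.e. martingales, differentiability of interval-c.e. functions, and Lebesgue differentiation of lower semicomputable functions.

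For ML-random sequences, the results of [1, 2] give

$$
\begin{gathered}
\text{not LR-hard}\Rightarrow\text{Oberwolfach random}\Rightarrow\text{density random}\\
\Rightarrow\text{not Turing above }\emptyset'\Rightarrow\text{non-porosity point}.
\end{gathered}\tag{1}
$$

Day and Miller [5] showed that the third implication is strict. The converses of the other three were open. For the first, see [8, §7], where the question is whether every LR-hard random sequence computes every K-trivial set. For the second, see [12, §6] and [14]. For the fourth, see [12, §4.2].

A related problem concerns Birkhoff's theorem for computable measure-preserving maps. The averages converge at ML-random points if the function is computable (V'yugin [16]), or if the function is lower semicomputable and the map is ergodic [3, 6]. Franklin and Towsner [7] left open the remaining case of a lower semicomputable function and a non-ergodic map. They showed that weak 2-randomness suffices. This was improved to Oberwolfach randomness in [12], which is still the bound recorded in [15].

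### New results

**Theorem A.** No LR-hard sequence is Oberwolfach random.

**Theorem B.** There is a density random sequence that is not Oberwolfach random.

**Theorem C.** Let $\mu$ be a computable probability measure on $2^{\mathbb N}$, let $T$ be a computable, almost everywhere defined, $\mu$-preserving map, and let $f\colon2^{\mathbb N}\to[0,\infty]$ be lower semicomputable. For every $\mu$-ML-random $z$, the averages $\frac1n\sum_{j<n}f(T^jz)$ converge in $[0,\infty]$. The limit is finite if $f$ is integrable.

**Theorem D.** Every ML-random sequence is truth-table reducible to an ML-random non-porosity point. In particular, some ML-random non-porosity point computes $\emptyset'$.

Thus the first implication in (1) is an equivalence, and the other three are strict. The sequence in Theorem B satisfies all the density, martingale and differentiation theorems above, yet computes every K-trivial set.

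Franklin and Towsner [7] showed that at each point that is not ML-random, the Birkhoff averages diverge for some computable $\lambda$-preserving map and some computable set. So Theorem C is optimal, and the notion they asked for is ML-randomness.

Call $Z$ *uniformly almost everywhere dominating* if it computes a function that, for almost every $X$, dominates all $X$-computable functions.

**Corollary.** For ML-random $Z$, the following are equivalent:

1. $Z$ computes every K-trivial set.
2. $Z$ is not Oberwolfach random.
3. $Z$ is LR-hard.
4. $Z$ is uniformly almost everywhere dominating.

Moreover, a set is K-trivial if and only if every LR-hard ML-random sequence computes it.

*Proof.* The equivalence 1⇔2 and the implication 2⇒3 are in [1], and 3⇔4 is in [10]. Theorem A is 3⇒2. In the last statement, "only if" is 3⇒1 and "if" is [8, Proposition 7.1]. ∎

### Conventions

We write $[\sigma]$ for the cylinder of a string $\sigma$, and put $\lambda_\sigma(A)=2^{|\sigma|}\lambda(A\cap[\sigma])$.

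To obtain a left-c.e. bounded test, it suffices to prove

$$\lambda V_n\le\beta-\beta_n+e_n\tag{2}$$

for a computable nonincreasing sequence of rationals $e_n\to0$. Indeed, we can replace $\beta_n$ by $\beta_n+e_0-e_n$. The normalization $\beta\le1$ used in [12] is obtained by dropping finitely many components and subtracting a rational.

The four proofs are independent of one another.

## 2. LR-hard sequences are not Oberwolfach random

Let $K^X$ denote prefix-free complexity relative to $X$, and $K^X_s$ its $s$-step approximation. Kjos-Hanssen, Miller and Solomon [10] proved that $Z$ is LR-hard if and only if $K^Z\le K^{\emptyset'}+O(1)$.

We will issue requests for short descriptions and sometimes cancel them. An LR-hard oracle must honour all requests that are never cancelled. If few oracles honour a request, we put them all into the test. If many do, the weight they have spent can fund an increase of $\beta$. We increase $\beta$ only when requests of total weight at least one fund the same increase.

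### The construction

We run one construction for each $d\in\mathbb N$, uniformly in $d$. Fix $d$.

We maintain a finite stack of *requests*, initially empty, and rationals $\beta_s$ with $\beta_0=0$. Request $r$ is created at stage $r$ with a *rank* $j_r\ge1$ and a *weight* $w_r=2^{-j_r}$. Each request in the stack is either *open* or *funded*. A funded request $r$ carries a rational *expiry value* $x_r$. A *cancelled* request leaves the stack forever.

Let $A_{r,s}$ be the clopen set of oracles $X$ such that

$$K_s^X(\langle d,q\rangle)\le j_q+d$$

holds for $q=r$ and for every request $q$ that is below $r$ when $r$ is created. These sets increase with $s$. Put $A_r=\bigcup_sA_{r,s}$.

Stage $s$ has four steps.

1. Put request $s$ on top of the stack and declare it open. Its rank is one plus the number of open requests below it.
2. Suppose some open request $r$ in the stack satisfies
$$\lambda A_{r,s}>\beta_s-\beta_r+2^{-r}.$$
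Take the lowest such $r$. Declare it funded, set $x_r=\beta_r+\lambda A_{r,s}$, and cancel all requests above it.
3. Every open request $r$ still in the stack is *admitted at stage $s$*: enumerate $A_{r,s}$ into $V_n$ for all $n\le r$.
4. Suppose the funded requests in the stack have total weight at least $1$. Let $\beta_{s+1}$ be their least expiry value. Take the lowest funded request with that value, declare it open, and cancel all requests above it. If the total weight is less than $1$, let $\beta_{s+1}=\beta_s$.

The classes $V_n$ are nested and uniformly $\Sigma^0_1$. By induction, all expiry values present at the start of step 4 of stage $s$ exceed $\beta_s$. Hence $(\beta_s)$ is nondecreasing.

Whenever a request changes status, everything above it is cancelled. So the rank of a request in the stack is always one plus the number of open requests below it.

Call a request *permanent* if it is never cancelled.

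**Lemma 2.1.** The permanent requests have total weight at most $2$. Infinitely many of them are open from some stage on.

*Proof.* The open requests in the stack have distinct positive ranks, so their total weight is less than $1$.

The funded weight is also less than $1$ at the start of every stage. Indeed, it can reach $1$ only in step 2, and then the newly funded request is on top. Step 4 then opens or cancels that request, which restores the bound. Any finitely many permanent requests are eventually in the stack together, so the first assertion follows.

Suppose that $r$ is declared funded at stages $s<s'$. In between, the approximation to $\beta$ reached $\beta_r+\lambda A_{r,s}$. Therefore $\lambda A_{r,s'}>\lambda A_{r,s}+2^{-r}$. It follows that every request changes status only finitely often.

Request $0$ is permanent. If $r$ is permanent, consider a stage from which neither $r$ nor any request below it changes status. After step 1 of the next stage there is a request immediately above $r$, and it is never cancelled. So there are infinitely many permanent requests.

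If only finitely many of them were eventually open, the ranks of the permanent requests would be bounded. This contradicts the bound on their total weight. ∎

**Lemma 2.2.** $\beta:=\sup_s\beta_s\le2^d$.

*Proof.* When step 4 increases $\beta_s$, every funded request $r$ satisfies

$$[\beta_s,\beta_{s+1})\subseteq[\beta_r,x_r)\subseteq[\beta_r,\beta_r+\lambda A_r),$$

and these requests have total weight at least $1$. Hence

$$\mathbf 1_{[0,\beta)}\le\sum_rw_r\mathbf 1_{[\beta_r,\beta_r+\lambda A_r)}.$$

If $X\in A_r$, then $w_r\le2^d\,2^{-K^X(\langle d,r\rangle)}$. Integrating and using Kraft's inequality gives

$$\beta\le\sum_rw_r\lambda A_r=\int\sum_{r:\,X\in A_r}w_r\,d\lambda(X)\le2^d.\qquad∎$$

**Lemma 2.3.** $\lambda V_n\le\beta-\beta_n+2^{-n+1}$.

*Proof.* Fix a stage $t$. Let $F$ be the set of requests $r\ge n$ admitted at some stage $\le t$. For $r\in F$, let $a(r)$ be the last such stage, and put $B_r=A_{r,a(r)}$. The part of $V_n$ enumerated by stage $t$ is $\bigcup_{r\in F}B_r$. By step 2,

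$$\lambda B_r\le\beta_{a(r)}-\beta_r+2^{-r}.\tag{3}$$

We claim that $B_q\subseteq B_r$ whenever $r,q\in F$ and $r<q\le a(r)$. Request $r$ is below $q$ when $q$ is created, so $A_{q,s}\subseteq A_{r,s}$ for all $s$. It therefore suffices to show $a(q)\le a(r)$.

Suppose $a(q)>a(r)$. Then $q$ stays in the stack from step 3 of stage $a(r)$ to step 3 of stage $a(q)$. During this period $r$ is not cancelled and does not change status. So $r$ is admitted at stage $a(q)$, contrary to the definition of $a(r)$. This proves the claim.

Let $r_1=\min F$, and let $r_{i+1}$ be the least element of $F$ greater than $a(r_i)$, as long as one exists. By the claim, the sets $B_{r_i}$ cover $\bigcup_{r\in F}B_r$. The intervals $[r_i,a(r_i)]$ are disjoint. Summing (3) over the $r_i$ gives the stated bound, and we let $t\to\infty$. ∎

**Proof of Theorem A.** By (2) and the last two lemmas, each construction produces a left-c.e. bounded test.

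The set of pairs $\langle d,r\rangle$ with $r$ permanent in construction $d$ is computable from $\emptyset'$. By Lemma 2.1 and the Kraft–Chaitin theorem relative to $\emptyset'$, all these pairs satisfy

$$K^{\emptyset'}(\langle d,r\rangle)\le j_r+2\log_2(d+2)+O(1).$$

Here $j_r$ is the rank in construction $d$, and the constant is independent of $d$ and $r$.

Let $Z$ be LR-hard. For sufficiently large $d$, we have $K^Z(\langle d,r\rangle)\le j_r+d$ for every permanent request $r$ of construction $d$. Fix such a $d$.

Requests below a permanent request are permanent, so $Z\in A_r$ for every permanent $r$. By Lemma 2.1, for each $n$ some permanent $r\ge n$ is admitted at all sufficiently large stages. Hence $Z\in A_r\subseteq V_n$, and the test captures $Z$. ∎

## 3. A density random that is not Oberwolfach random

**Proposition 3.1.** Let $0=M_0\le M_1\le\cdots$ be uniformly computable rational-valued martingales whose values at the empty string are at most $1$, and let $M=\sup_sM_s$. There are a sequence $Z$ captured by a left-c.e. bounded test, and stages $0=s_0<s_1<\cdots$, such that for every $k$,

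$$\limsup_n\,(M-M_{s_k})(Z{\upharpoonright}n)\le\frac2{k+1}.\tag{4}$$

**Proof of Theorem B from the proposition.** Let $(G_e)$ be a universal ML-test, and let $(U_e)$ list all $\Sigma^0_1$ classes. Using increasing clopen approximations, put

$$M_s(\sigma)=\frac14\sum_{e<s}\big(\lambda_\sigma(G_{e,s})+2^{-e}\lambda_\sigma(U_{e,s})\big).$$

Take $Z$ as in the proposition. It is not Oberwolfach random. By (4) with $k=0$, $M$ is bounded along $Z$. Hence $Z\notin\bigcap_eG_e$, and $Z$ is ML-random.

Suppose $Z\notin U_e$, and fix $k$. For large $n$, the cylinder $[Z{\upharpoonright}n]$ misses the clopen set $U_{e,s_k}$. Therefore

$$2^{-e-2}\lambda_{Z\upharpoonright n}(U_e)\le(M-M_{s_k})(Z{\upharpoonright}n).$$

Since $k$ is arbitrary, (4) gives $\lambda_{Z\upharpoonright n}(U_e)\to0$. So every $\Pi^0_1$ class containing $Z$ has dyadic density one at $Z$. For ML-random $Z$, this is equivalent to density randomness by a theorem of Khan and Miller ([9]; see also [12, §2.2]). ∎

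We now prove the proposition. Like Nies's golden run method [13], the proof uses a tree of procedure calls and selects successful runs non-effectively.

Obtaining (4) requires many attempts inside the same cylinder. This multiplies the constant in the measure bound for the test. We cancel the loss by making two processes share the same increases of the left-c.e. real, which roughly halves the constant each time it is done.

### Runs and constraints

Put $L_k=2^{k+2}$ and $\theta_k=2-2^{-k}$. Divide the *depths* $0,1,2,\dots$ into consecutive blocks. Block $k\ge0$ consists of $k+3$ *split* depths followed by one *repeat* depth.

The construction is a single sequential computation organized into *runs*. A run can call a child, which is a run of the next depth. A run can also *report* a positive number to its parent. It is then suspended until the parent *resumes* it. Control passes to the child at a call or resumption, and to the parent at a report or termination. Each of these four actions takes one unit of time.

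A run whose depth lies in block $k$ has a string $\sigma$ and a tuple of times $\vec s=(s_0,\dots,s_k)$ with $s_0=0$. We call $[\sigma]$ its cylinder. For $t\ge s_k$, define the martingale

$$N^{\vec s}_t(\tau)=\sum_{i\le k}\big(M_t(\tau)-M_{s_i}(\tau)\big).$$

A *constraint* is a pair $(\tau,\vec s)$. If $\vec s$ has length $k+1$, the constraint is *violated at time $t$* when $N_t^{\vec s}(\tau)>\theta_k$. Violation is decidable and persists at later times.

Each run has finitely many constraints.

- The root is called at time $0$, with depth $0$, the empty string $\langle\rangle$ and the tuple $(0)$. Its only constraint is $(\langle\rangle,(0))$.
- Suppose a run with string $\sigma$ calls a child with string $\rho\succeq\sigma$ and tuple $\vec u$. The child inherits all constraints of its parent. It also receives $(\tau,\vec u)$ for every $\tau$ with $\sigma\preceq\tau\preceq\rho$.

A run is *blocked* when one of its constraints is violated. The root is never blocked, since $M_t(\langle\rangle)\le1=\theta_0$.

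### Instructions

Let $R$ be a run in block $k$, with string $\sigma$ and tuple $\vec s$. If $R$ is blocked at the time it is called, it reports $2^{-|\sigma|}$ and terminates when resumed. Otherwise it acts as follows, without checking its constraints again.

**At a repeat depth.** Call $L_k$ children in turn, each after the previous one has terminated. Each has string $\sigma$ and tuple $(s_0,\dots,s_k,u)$, where $u$ is the time at which it is called. When a child reports $\delta$, report $\delta/L_k$, and on being resumed, resume that child. Terminate after the last child terminates.

**At a split depth.** All children have tuple $\vec s$. Call a *main* child with string $\sigma0$. Whenever it reports $\delta$, *serve* that report as follows.

1. In the part of $[\sigma1]$ not yet used by $R$, choose finitely many disjoint cylinders of total measure $\delta$, given by strings of length at least $|\sigma|+2$.
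2. Call an *auxiliary* child on each of these strings in turn, each after the previous one has terminated. When an auxiliary child reports $\eta$, report $2\eta$, and on being resumed, resume that child.
3. When all these children have terminated, resume the main child.

Terminate after the main child terminates.

The root is resumed immediately after each of its reports.

### Verification

**Lemma 3.2.** The choices in the split instruction are always possible. The reports of a run with string $\sigma$ are dyadic rationals of total at most $2^{-|\sigma|}$, with equality if the run terminates. If a split run has children and terminates, their cylinders partition $[\sigma]$.

*Proof.* At any time the runs called so far form a finite tree, and we argue by induction from its leaves. The assertions are immediate for runs without children and for repeat runs.

In a split run, the main child reports a total of at most $\lambda[\sigma0]=\lambda[\sigma1]$. So the unused clopen part of $[\sigma1]$ always has room for the next dyadic amount. The auxiliary children report a total of at most $\lambda[\sigma1]$, and the run doubles these reports. On termination, all these inequalities are equalities. ∎

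**Lemma 3.3.** A run that terminates at time $t$ is blocked at time $t$.

*Proof.* We use induction on $t$. Suppose that $R$, with string $\sigma$ and tuple $\vec s=(s_0,\dots,s_k)$, terminates at time $t$ and is not blocked. Then it has children, all of which have terminated. Also $N_t^{\vec s}(\sigma)\le\theta_k$.

Suppose $R$ is a split run. Each child has a violated constraint that is not inherited from $R$. By Lemma 3.2, $[\sigma]$ is therefore covered by finitely many cylinders $[\tau]$ with $\tau\succeq\sigma$ and $N_t^{\vec s}(\tau)>\theta_k$. Averaging over the minimal such $\tau$ gives $N_t^{\vec s}(\sigma)>\theta_k$, a contradiction.

Suppose $R$ is a repeat run. Let its $i$th child be called at time $u_i$ and terminate at time $v_i$. The only new constraint of that child must be violated at time $v_i$, so

$$N^{\vec s}_{v_i}(\sigma)+M_{v_i}(\sigma)-M_{u_i}(\sigma)>\theta_{k+1}.$$

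Hence $M_{v_i}(\sigma)-M_{u_i}(\sigma)>\theta_{k+1}-\theta_k=2^{-k-1}$. The intervals $[u_i,v_i]$ are disjoint, so

$$N_t^{\vec s}(\sigma)\ge M_t(\sigma)>L_k2^{-k-1}=2>\theta_k.$$

This is again a contradiction. ∎

**Lemma 3.4.** There are runs $R_0,R_1,\dots$ such that $R_0$ is the root and $R_{d+1}$ is a child of $R_d$. The union $Z$ of their strings satisfies (4).

*Proof.* A run with finitely many descendants makes only finitely many reports, by induction from the leaves. By Lemma 3.3 the root never terminates, so the computation takes infinitely many steps. Hence the root has infinitely many descendants.

Any run with infinitely many descendants has a child with infinitely many descendants. This is clear for a repeat run. For a split run, if the main child has finitely many descendants, then it makes finitely many reports. There are then only finitely many auxiliary children, and one of them has infinitely many descendants. This gives the sequence $(R_d)$.

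The strings of these runs lengthen at every split depth, so $Z$ is infinite. Their tuples are initial segments of one sequence $0=s_0<s_1<\cdots$.

No $R_d$ is blocked when it is called, since it has a child. The calling times tend to infinity and constraints are inherited. Thus no constraint of any $R_d$ is ever violated.

Fix $k$. Every sufficiently long $\tau\prec Z$ occurs in such a constraint $(\tau,(s_0,\dots,s_j))$ with $j\ge k$. Consequently

$$(k+1)(M-M_{s_k})(\tau)\le\sum_{i\le j}(M-M_{s_i})(\tau)\le\theta_j<2.\qquad∎$$

Let $V_n$ be the union of the cylinders of all runs of depth $n$. These classes are nested, uniformly $\Sigma^0_1$, and contain $Z$.

Let $\gamma_n$ be the total reported by the root before time $n$, and put $\gamma=\lim_n\gamma_n\le1$. Let $m(n)$ be the number of split depths less than $n$. By (2), the following lemma completes the proof of Proposition 3.1.

**Lemma 3.5.** $\lambda V_n\le2(\gamma-\gamma_n)+(3/4)^{m(n)}$.

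*Proof.* First consider the runs that never terminate. The parent of such a run never terminates either. A repeat run has at most one nonterminating child. A split run has at most two, the main child and one auxiliary child, and their cylinders occupy at most $3/4$ of its cylinder. So the cylinders of the nonterminating runs of depth $n$ have total measure at most $(3/4)^{m(n)}$.

For the terminating runs, define constants

$$c_d=\begin{cases}2L_k&\text{if $d$ is the repeat depth of block $k$},\\ (c_{d+1}+1)/2&\text{if $d$ is a split depth}.\end{cases}$$

All $c_d$ are at least $1$. At the first depth of block $k$, the value is

$$1+(2^{k+3}-1)2^{-(k+3)}<2.$$

In particular $c_0<2$, and $c_d\ge L_kc_{d+1}$ at the repeat depth of block $k$.

Fix $n$. Call a report *counted* if it is made at a time $\ge n$ and the reporting run is later resumed. Let $p(R)$ be the total of the counted reports of $R$. For $R$ of depth $d\le n$, let $E(R)$ be the union of the cylinders of the terminating runs of depth $n$ that descend from or equal $R$. We prove

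$$\lambda E(R)\le c_d\,p(R)\tag{5}$$

by downward induction on $d$.

A run of depth $n$ is called at a time $\ge n$. If it terminates, all its reports are counted, and (5) follows from Lemma 3.2. If it does not terminate, $E(R)$ is empty. The set $E(R)$ is also empty when $d<n$ and $R$ has no children.

For the remaining cases, note that when $R$ passes on a counted report of a child, its own report is counted. Indeed, its report is made later than the child's, and $R$ is resumed before the child is.

If $R$ is a repeat run, summing over its children $S$ gives

$$\lambda E(R)\le c_{d+1}\sum_Sp(S)\le c_{d+1}L_k\,p(R)\le c_d\,p(R).$$

Suppose $R$ is a split run, and let $P$ be the total of the counted reports of its main child. Consider the auxiliary children that serve these counted reports. They are called after time $n$, and they all terminate, because the main child is resumed. Their cylinders have total measure $P$. By Lemma 3.2, their counted reports also total $P$.

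Let $Q$ be the total of the counted reports of all other auxiliary children. Then $p(R)\ge2(P+Q)$. Apply the inductive hypothesis to the main child and to these other auxiliary children. For the auxiliary children serving counted reports, use the measure of their cylinders instead. This gives

$$\lambda E(R)\le c_{d+1}P+P+c_{d+1}Q\le\frac{c_{d+1}+1}{2}\cdot2(P+Q)\le c_d\,p(R).$$

This proves (5). For the root, $p(R)=\gamma-\gamma_n$ and $c_0<2$, so the lemma follows. ∎

## 4. Birkhoff's theorem at Martin-Löf random points

We adapt Bishop's method for upcrossing inequalities [4], which also underlies [16]. The new point is to tie the approximation stage to the length of the average: a low average of length $t$ is tested with the $t$th approximation to $f$. Crossings then become $\Sigma^0_1$ events.

**Proposition 4.1.** Let $T$ preserve a probability measure $\mu$. Let $0=f_0\le f_1\le\cdots$ be finite measurable functions, and let $0<a<b$. Let $N(x)$ be the supremum of those $k$ for which there are integers

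$$0=t_0<n_1<t_1<\cdots<n_k<t_k$$

such that, for $1\le i\le k$,

$$\sum_{t_{i-1}\le j<n_i}f_{t_i}(T^jx)>bn_i\qquad\text{and}\qquad\sum_{j<t_i}f_{t_i}(T^jx)<at_i.\tag{6}$$

Then $\int N\,d\mu\le2b/(b-a)$.

*Proof.* Define $N_H$ in the same way, with the restriction $t_k\le H$. By monotone convergence, it suffices to bound $\int N_H\,d\mu$ for each $H$.

For integers $0\le u\le v\le H$, put

$$w_x(u,v)=av-bu-\sum_{u\le j<v}f_v(T^jx).$$

A *system* is a possibly empty list of pairs $(u_l,v_l)$ with

$$0\le u_1<v_1\le u_2<v_2\le\cdots\le u_m<v_m\le H.$$

Its weight at $x$ is $\sum_lw_x(u_l,v_l)$. Let $\Lambda(x)$ be the maximum weight of a system, and let $m(x)$ be the least number of pairs in a system attaining it. Both functions are measurable and bounded, with $0\le\Lambda\le aH^2$. Fix $x$ and a maximizing system with $m(x)$ pairs.

*Step 1: $N_H(x)\le2m(x)$.* Take a sequence satisfying (6) with $t_k\le H$. We show that each open interval $(t_{i-1},t_i)$ contains an endpoint of the system. Suppose one does not. Then each pair $(u,v)$ of the system satisfies

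$$v\le t_{i-1},\qquad\text{or}\qquad u\ge t_i,\qquad\text{or}\qquad u\le t_{i-1}<t_i\le v.$$

If there is no pair of the third kind, we can insert $(n_i,t_i)$. Its weight is

$$\Big(at_i-\sum_{j<t_i}f_{t_i}(T^jx)\Big)+\Big(\sum_{j<n_i}f_{t_i}(T^jx)-bn_i\Big)>0,$$

contradicting maximality.

Otherwise let $(u,v)$ be of the third kind, and write $t=t_{i-1}$ and $n=n_i$. Replacing $(u,v)$ by $(u,t)$ and $(n,v)$ changes the weight by

$$at+\sum_{u\le j<t}(f_v-f_t)(T^jx)+\Big(\sum_{t\le j<n}f_v(T^jx)-bn\Big).$$

This is positive by (6), because $v\ge t_i$. If $u=t$, we omit the degenerate pair $(u,t)$, whose weight $(a-b)u$ is not positive. Maximality is again contradicted.

*Step 2: $\Lambda(Tx)\ge\Lambda(x)+(b-a)m(x)-b$.* Shift the system one place to the left. For $u\ge1$, the inequality $f_{v-1}\le f_v$ gives

$$w_{Tx}(u-1,v-1)\ge w_x(u,v)+b-a.$$

At most one pair has $u=0$. Replace it by $(0,v-1)$, for which

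$$w_{Tx}(0,v-1)\ge w_x(0,v)-a=w_x(0,v)+(b-a)-b.$$

If $v=1$, the new pair has weight zero and is omitted. Summing over the pairs proves Step 2.

Since $T$ preserves $\mu$, integrating Step 2 gives $\int m\,d\mu\le b/(b-a)$. Step 1 now gives the result. ∎

**Proof of Theorem C.** Write $f=\sup_tf_t$, where $0=f_0\le f_1\le\cdots$ is a computable sequence of rational-valued functions, each depending on finitely many bits. Let $D$ be the set of points at which all iterates of $T$ are defined. It is a $\Pi^0_2$ class of full measure, so it contains every $\mu$-ML-random point.

Fix rationals $0<a<b$. On $D$, condition (6) depends on finitely many bits of finitely many iterates. So the sets $\{N\ge k\}$ agree on $D$ with uniformly $\Sigma^0_1$ classes. By Proposition 4.1, these classes have measure at most $2b/((b-a)k)$. Hence $N(z)<\infty$ for every $\mu$-ML-random $z$.

Let $z$ be such a point, and write $A_n=\frac1n\sum_{j<n}f(T^jz)$. If some $f(T^jz)$ is infinite, then $A_n=\infty$ for all large $n$. Otherwise, suppose for a contradiction that

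$$\liminf_nA_n<a<b<\limsup_nA_n$$

for some rationals $a,b$. Given $t_{i-1}$, we can choose $n_i>t_{i-1}$ with

$$\sum_{t_{i-1}\le j<n_i}f(T^jz)>bn_i.$$

We can then choose $t_i>n_i$ such that $A_{t_i}<a$, and so large that the displayed inequality still holds with $f_{t_i}$ in place of $f$. Both parts of (6) hold. Continuing indefinitely gives $N(z)=\infty$, a contradiction. So $(A_n)$ converges.

Finally, suppose $f$ is integrable. By the maximal ergodic inequality, the set of points at which some average exceeds $k$ has measure at most $\frac1k\int f\,d\mu$. These sets are uniformly $\Sigma^0_1$ on $D$, so the averages are bounded at $z$. ∎

## 5. A Turing complete non-porosity point

Fix an ML-random sequence $Y=Y(1)Y(2)\cdots$. We code $Y$ by majority votes. The resulting conditional measure is locally almost uniform at its typical points, and this excludes porosity.

Divide $\mathbb N$ into consecutive blocks $B_1,B_2,\dots$ with $|B_k|=16^k+1$. Let $\nu=\nu_Y$ be the measure under which the blocks are independent, and block $k$ is uniformly distributed among the strings with majority bit $Y(k)$. This measure has no atoms, so we may also regard it as a measure on $[0,1]$.

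Let $q_k(\tau)$ be the $\lambda$-probability, conditional on $[\tau]$, that block $k$ has majority $Y(k)$. Then

$$\nu[\tau]=2^{-|\tau|}\prod_k2q_k(\tau),\tag{7}$$

where all but finitely many factors equal $1$.

**Lemma 5.1.** $\nu$-almost every sequence is ML-random.

*Proof.* Under $\lambda$, the majority bits are independent and fair. Hence $\lambda=\int\nu_X\,d\lambda(X)$. Let $(G_e)$ be a universal ML-test. The function $X\mapsto\sum_e\nu_X(G_e)$ is lower semicomputable and has integral $\sum_e\lambda G_e<\infty$. It is therefore finite at the ML-random point $Y$. So $\nu(\bigcap_eG_e)=0$. ∎

**Lemma 5.2.** For $\nu$-almost every $Z$ and every $c\ge1$, the following holds for all sufficiently large $n$. If $|\tau|=n$, and $\tau$ and $Z{\upharpoonright}n$ differ by at most $c$ as binary integers, then

$$\tfrac12\nu[Z{\upharpoonright}n]\le\nu[\tau]\le2\nu[Z{\upharpoonright}n].$$

*Proof.* We use the standard fact that every atom of the binomial distribution with parameters $(\ell,1/2)$ has mass at most $\ell^{-1/2}$. Almost surely, all large $k$ satisfy:

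- **(a)** the numbers of zeros and ones of $Z$ in $B_k$ differ by more than $2^{k+2}$;
- **(b)** $Z$ has no $k^2$ consecutive equal bits in $B_k$;
- **(c)** $q_k(Z{\upharpoonright}n)\ge k^{-2}$ for all $n$.

To see this, note that an event depending on one block has $\nu$-probability at most twice its $\lambda$-probability. So (a) fails with probability $O(2^{-k})$, and (b) fails with probability $O(16^k2^{-k^2})$.

For (c), partition the failure event according to the shortest initial part of block $k$ at which $q_k<k^{-2}$. Each part has $\nu$-probability $2q_k$ times its $\lambda$-probability. So (c) fails with probability at most $2k^{-2}$. The Borel–Cantelli lemma applies.

Fix such a $Z$, with majority $Y(k)$ in every block. Let $n$ be large, with position $n-1$ in $B_k$. By (b), carries and borrows propagate through fewer than $2k^2$ equal bits. Hence $\tau$ and $Z{\upharpoonright}n$ agree outside their last $2k^2+\lceil\log_2c\rceil+1\le k^3$ positions.

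These positions lie in $B_{k-1}\cup B_k$. By (a), the majority in $B_{k-1}$ is unchanged. So only the $k$th factor in (7) can differ. Let $\ell$ be the number of positions of $B_k$ that are at least $n$.

If $\ell\le2^k$, every extension of either string differs from $Z$ in at most $2^k+k^3\le2^{k+1}$ positions of $B_k$. By (a), $q_k(\tau)=q_k(Z{\upharpoonright}n)=1$.

If $\ell>2^k$, changing one bit of a string of length $n$ changes $q_k$ by at most $\ell^{-1/2}$. Using (c), for large $k$ we get

$$|q_k(\tau)-q_k(Z{\upharpoonright}n)|\le k^32^{-k/2}\le\tfrac12k^{-2}\le\tfrac12q_k(Z{\upharpoonright}n).$$

In both cases the lemma follows from (7). ∎

**Proof of Theorem D.** The density theorem for Radon measures [11, Corollary 2.14] states that, for each closed set $C$ and $\nu$-almost every $z\in C$,

$$\lim_{r\to0}\frac{\nu((z-r,z+r)\setminus C)}{\nu((z-r,z+r))}=0.\tag{8}$$

There are only countably many $\Pi^0_1$ classes. So we can choose $z=0.Z$ such that $Z$ is ML-random, has block majorities $Y(k)$, satisfies Lemma 5.2, and satisfies (8) for every $\Pi^0_1$ class containing $z$. Taking majorities is a truth-table reduction of $Y$ to $Z$.

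Suppose a $\Pi^0_1$ class $C\ni z$ is porous at $z$ with constant $\varepsilon$. Put $c=\lceil6/\varepsilon\rceil$. Given a small radius $r$ witnessing porosity, choose $n$ with $\varepsilon r/6<2^{-n}\le\varepsilon r/3$.

Then $(z-r,z+r)\setminus C$ contains a dyadic interval of length $2^{-n}$. Also, $(z-r,z+r)$ is covered by the $2c+1$ dyadic intervals of that length lying within $c$ places of the one containing $z$. By Lemma 5.2, the ratio in (8) is at least $1/(4(2c+1))$. This holds for arbitrarily small $r$, contradicting (8).

So $z$ is a non-porosity point. Taking $Y$ to be Chaitin's $\Omega$ gives $Z\ge_T\emptyset'$. ∎
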